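# Yudovich's uniqueness theorem holds on all $C^{1,\alpha}$ domains if and only if $\alpha\ge 1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded simply connected planar domain on which the unforced Euler equations have uncountably many solutions with bounded vorticity and the same initial datum. The boundary is $C^{1,\alpha}$ for every $\alpha<1/2$, and the initial vorticity is continuous and positive. We also prove uniqueness on every bounded simply connected $C^{1,1/2}$ domain, even for unbounded vorticity in Yudovich's class.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a bounded simply connected domain. A vorticity $\omega$ determines the velocity $u=\nabla^\perp\Delta^{-1}\omega$, where $\Delta$ is the Dirichlet Laplacian and $\nabla^\perp=(-\partial_y,\partial_x)$. We call $\omega\in L^\infty(0,T;L^4(\Omega))$ a *weak solution* of the Euler equations with datum $\omega_0$ if
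$$
\int_0^T\!\!\int_\Omega\omega\,(\partial_t\varphi+u\cdot\nabla\varphi)+\int_\Omega\omega_0\,\varphi(0,\cdot)=0\qquad\text{for all }\varphi\in C_c^\infty([0,T)\times\Omega).
$$
A *Yudovich solution* is a bounded weak solution. This is the definition used in [AN1, HZ2].

### Previous results

Gérard-Varet and Lacave [GL] proved that a global Yudovich solution exists for every such $\Omega$ and every $\omega_0\in L^\infty(\Omega)$. Uniqueness for all bounded data was known on the following domains:

* Smooth domains (Yudovich [Y1]).
* Domains that are $C^{1,1}$ apart from finitely many corners of angle at most $\pi/2$ (Bardos, Di Plinio and Temam [BDT]; Lacave, Miot and Wang [LMW]; Di Plinio and Temam [DT]).
* A class slightly larger than the $C^{1,\alpha}$ domains with $H^{3/2}$ boundary (Agrawal and Nahmod [AN1]). It contains all $C^{1,\alpha}$ domains with $\alpha>1/2$, and all convex $C^{1,\alpha}$ domains.

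On rougher domains, uniqueness was known when $\omega_0$ is constant near the boundary [La, LZ, HZ1, HZ2], or under sign and support conditions at an obtuse corner [AN2]. Agrawal and Nahmod [AN1] call uniqueness on general domains a major open problem, and point out that their theorem does not cover general $C^{1,\alpha}$ domains with $\alpha\le1/2$.

Non-uniqueness is known for *unbounded* vorticity, both with a force [V] and, recently, without one [Ch, Co, HQSZ]. To our knowledge there was no example with bounded vorticity on any bounded simply connected domain.

### New results

**Theorem 1.** For every $\varepsilon>0$ there are a bounded simply connected domain $\Omega$ and a function $\omega_0\in C(\overline\Omega)$ such that:

1. $\partial\Omega$ is $C^{1,\alpha}$ for every $\alpha<1/2$, and is $C^\infty$ except at one point;
2. $|\omega_0-1|\le\varepsilon$;
3. there are uncountably many global Yudovich solutions with datum $\omega_0$.

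Following [Y2, K], call a continuous function $\Theta:[4,\infty)\to[1,\infty)$ *admissible* if
$$
\int_0^1\frac{ds}{\beta(s)}=\infty,\qquad\text{where }\beta(s)=\inf_{p\ge4}\,p\,\Theta(p)\,s^{1-1/p}.
$$
Constants and $\log p$ are admissible.

**Theorem 2.** Let $\Omega$ be a bounded simply connected $C^{1,1/2}$ domain and let $\Theta$ be admissible. Then each datum has at most one weak solution with $\|\omega\|_{L^\infty_tL^p_x}\le\Theta(p)$ for all $p\ge4$.

**Corollary.** Let $0<\alpha\le1$. Yudovich solutions are unique on all bounded simply connected $C^{1,\alpha}$ domains if and only if $\alpha\ge1/2$.

We do not decide uniqueness on general convex domains or on polygons with obtuse angles.

### Ideas

Our starting point is Yudovich's stability argument in the form given by Kelliher [K]. If a velocity gradient has $L^p$ norms at most $Cp\Theta(p)$, then the squared distance between two solutions satisfies $L(t)\le a+C\int_0^t\beta(L)$. Osgood's lemma gives uniqueness when $a=0$ and a quantitative bound when $a$ is small.

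For Theorem 2 we change variables so that this gradient bound becomes true. The change of variables modifies one from [AN1]: we replace the conformal Jacobian by the harmonic extension of its boundary values.

For Theorem 1, consider a stretch of wall of length $\ell$ that oscillates with wavelength $h$ and slope $h^\alpha$. Fluid passing at height $y$ is delayed by about $\ell h^{2\alpha}e^{-2y/h}$. It is therefore sheared by about $\ell h^{2\alpha-1}$, which can be large when $\alpha<1/2$.

We use a sequence of such rough patches, and one packet of vorticity for each patch. Patch $n$ converts a tiny vertical displacement of packet $n$ into a phase shift of order one. This changes the velocity induced by packet $n$, and so displaces the larger packet $n-1$ vertically before it reaches its own patch. Between the patches, the Osgood estimate in its Lagrangian form [MP] controls all other interactions.

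Unmixing by shear is the Orr mechanism, which also drives echo chains [BM, DZ]. The scheme of passing a vanishing seed from fine to coarse scales appears, with different amplifiers and unbounded vorticity, in [Ch, HQSZ].

### Conformal coordinates

Let $\Phi:U\to\Omega$ be conformal and put $J=|\Phi'|^2$. Writing $\omega$ again for $\omega\circ\Phi$, the weak formulation becomes that of
$$
\partial_t(J\omega)+\operatorname{div}(v\omega)=0,\qquad v=\nabla^\perp\psi,\qquad\Delta\psi=J\omega,\qquad\psi|_{\partial U}=0. \tag{1}
$$
Particles in $U$ move with velocity $v/J$.

## 2. Proof of Theorem 2

Take $U=\mathbb D$, with polar coordinates $(r,\theta)$, and put $\varrho=1-r^2$. By the Kellogg–Warschawski theorem [P, Ch. 3], $\Phi'$ lies in $C^{1/2}(\overline{\mathbb D})$ and does not vanish. Hence $|\Phi''|+|\nabla J|\le C\varrho^{-1/2}$.

**Step 1: the change of variables.** Let $J^*>0$ be the harmonic extension of $J|_{\partial\mathbb D}$, and let $R=J^*-J$. Then
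$$0\le-\Delta R=4|\Phi''|^2\le C/\varrho .$$
Since $\Delta\big(\varrho\log(e^2/\varrho)\big)\le-4/\varrho$, the maximum principle and the interior gradient estimate give
$$
0\le R\le C\varrho\log(e/\varrho),\qquad|\nabla R|\le C\log(e/\varrho). \tag{2}
$$

Let $\mathcal H$ be holomorphic, with $\operatorname{Re}\mathcal H=J^*/J^*(0)$ and $\mathcal H(0)=1$. By Privalov's theorem on conjugate functions, $\mathcal H\in C^{1/2}(\overline{\mathbb D})$. Define
$$
g(z)=\operatorname{Im}\int_0^z\frac{\mathcal H(\zeta)-1}{\zeta}\,d\zeta,\qquad F(z)=ze^{ig(z)}.
$$
Then $1+\partial_\theta g=J^*/J^*(0)>0$. So $F$ is a $C^1$ diffeomorphism of $\overline{\mathbb D}$ that preserves each circle $|z|=r$. It is smooth in $\mathbb D$, and $|\nabla^2F|\le C\varrho^{-1/2}$.

**Step 2: the new velocity.** For a solution of (1), set
$$
q=\frac{J\omega}{\det DF}\circ F^{-1},\qquad V=\frac{v\cdot\nabla F}{J}\circ F^{-1}.
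$$
Testing (1) with $\varphi\circ F$ gives $\partial_tq+\operatorname{div}(qV)=0$. We claim that $V$ is tangent to $\partial\mathbb D$ and that
$$
\|\nabla V\|_p\le Cp\,\Theta(p)\qquad(p\ge4). \tag{3}
$$

On the disc, the Calderón–Zygmund estimate gives $\|v\|_{W^{1,p}}\le Cp\|\omega\|_p$. Taking $p=4$ and using Morrey's inequality, $v$ is bounded and its radial component satisfies $|v_r|\le C\varrho^{1/2}$. Constants in this section may depend on $\Theta(4)$. For $r\ge1/2$,
$$
V\circ F=\frac{v_r}{J}\,\partial_rF+\frac{iF}{rJ^*(0)}\,v_\theta\Big(1+\frac RJ\Big).
$$
This shows tangency. Differentiating and using (2),
$$
|\nabla(V\circ F)|\le C\big(|\nabla v|+|v_r|\varrho^{-1/2}+|v|\log(e/\varrho)\big)\le C|\nabla v|+C\log(e/\varrho).
$$
The final bound is immediate for $r\le1/2$. Since $\|\log(e/\varrho)\|_p\le Cp$, (3) follows.

**Step 3: the energy estimate.** Take two solutions with the same datum. Solve $\Delta\phi=q_1-q_2$ with $\phi|_{\partial\mathbb D}=0$, and put $L=\|\nabla\phi\|_2^2$. Composition with $F$ is an isomorphism of $H^1_0$, so
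$$
\|V_1-V_2\|_2\le C\|J(\omega_1-\omega_2)\|_{H^{-1}}\le C\|q_1-q_2\|_{H^{-1}}\le CL^{1/2}.
$$

Each $q_i$ is Lipschitz in time with values in $H^{-1}$. Thus $L$ is Lipschitz, $L(0)=0$, and
$$
\tfrac12L'=-\int(V_1\cdot\nabla\phi)\,\Delta\phi-\int q_2\,(V_1-V_2)\cdot\nabla\phi .
$$
On the boundary both $V_1\cdot n$ and $V_1\cdot\nabla\phi$ vanish. Integrating by parts, the first term on the right therefore equals
$$\int\nabla\phi\cdot(\nabla V_1)\nabla\phi-\tfrac12\int(\operatorname{div}V_1)|\nabla\phi|^2 .$$

The function $f=|\nabla\phi|^2+|V_1-V_2|^2$ is uniformly bounded, and $\int f\le CL$. By Hölder's inequality and (3), as in [K, §4],
$$
L'\le C\int(|\nabla V_1|+|q_2|)\,f\le Cp\,\Theta(p)\,L^{1-1/p}\qquad\text{for every }p\ge4 .
$$
So $L'\le C\beta(L)$, and Osgood's lemma gives $L\equiv0$. $\square$

The rest of the paper proves Theorem 1.

## 3. The domain

Write $z=x+iy$ and $B_r^+=\{|z|<r,\ y>0\}$. Fix a smooth convex domain $U$ with $B_1^+\subset U\subset B_2^+$. Fix also $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and $\int\chi=3$.

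With $N=N_n=n!$, define
$$
h_n=\prod_{j\le n}N_j^{-2},\qquad c_n=N^{-4},\qquad w_n=N^{-15},\qquad\ell_n=N^{-16},\qquad c_n^\pm=c_n\pm w_n,
$$
$$
\sigma_n=\sqrt{2\pi}\,e^{-2}N^{14},\qquad\lambda_n=N^{11}h_n,\qquad L_n=10\lambda_{n-1}.
$$
We use the indices $n\ge n_0$, where $n_0$ is taken sufficiently large. Note that $h_{n-1}=N^2h_n$ and $Nh_{n-1}\le L_n\le N^{13}h_n$.

**Conventions.** Unless stated otherwise, constants $C$ and those in $O(\cdot)$ depend only on $U$ and $\chi$. We write $a=\tilde O(b)$ if $|a|\le n^Cb$. We will use the following facts without comment:

* $\log(1/h_n)=\tilde O(1)$.
* $N_{n+j}/N_n$ and its reciprocal are $\tilde O(1)$ for $|j|\le2$.
* For each fixed $k$, $h_n\le N^{-k}$ once $n$ is large.

Define $\Phi$ on $U$ by $\Phi(0)=0$ and
$$
\Phi'=1+\sum_{n\ge n_0}f_n,\qquad f_n(z)=N^{15}h_n^{1/2}\Big(\frac z{c_n}\Big)^4\exp\Big(-\frac{(z-c_n)^2}{\ell_n^2}+\frac{iz}{h_n}\Big).
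$$
Put $J=|\Phi'|^2$. Define the *patches* $P_n$ and the boxes $Q_n$ by
$$
P_n=\{|x-c_n|<w_n/2,\ y<h_{n-1}/2\},\qquad Q_n=\{|x-c_n|\le2w_n,\ h_n/2\le y\le2h_n\}.
$$
Finally, let
$$
\xi_n(x,y)=\int_{c_n^-}^xJ(s,y)\,ds,\qquad D_n(y)=\xi_n(c_n^+,y).
$$

**Lemma 3.**

(a) We have $|\Phi'-1|\le1/10$. The map $\Phi$ is injective on $\overline U$, and $\Omega=\Phi(U)$ has the boundary regularity stated in Theorem 1.

(b) Outside the patches, $|\nabla J|\le C$ and $|J-1|\le C|z|^4$.

(c) On $Q_n$ we have $|\partial_y\xi_n|\le CN^{14}$ and
$$
D_n'(y)=-\sigma_n\big(1+O(N^{-1}+|y/h_n-1|)\big).
$$

*Proof.* Let $e_n=\exp\big(-(x-c_n)^2/\ell_n^2-y/(2h_n)\big)$. On $\overline U$ we have $y^2/\ell_n^2\le y/(2h_n)$, so
$$
|f_n|\le N^{31}h_n^{1/2}|z|^4e_n,\qquad|f_n^{(j)}|\le C_jN^{31}h_n^{1/2-j}e_n .
$$
Hence $\|f_n\|_{C^\alpha}\le CN^{31}h_n^{1/2-\alpha}$, which is summable for $\alpha<1/2$. Also $|\Phi'-1|\le1/10$ for large $n_0$. Since $U$ is convex, $\Phi$ is bi-Lipschitz on $\overline U$.

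Outside $P_n$ we have $e_n\le e^{-N^2/4}$, which is eventually smaller than any power of $h_n$. The sets $P_n\cap\overline U$ shrink to the origin. This gives (b) and the smoothness of $\Phi$ on $\overline U\setminus\{0\}$, and completes (a).

For (c), put $g=\Phi'-f_n$. The box $Q_n$ meets no patch other than $P_n$, so $|g|+|g'|\le C$ there. Write
$$J=|g|^2+2\operatorname{Re}(\bar gf_n)+|f_n|^2 .$$
The first term contributes $O(1)$ to $\partial_y\xi_n$. So does the second, after writing $\partial_yf_n=i\partial_xf_n$ and integrating by parts in $x$. For the third, direct differentiation gives, on $Q_n$,
$$
\partial_y|f_n|^2=-2N^{30}e^{-2y/h_n}e^{-2(x-c_n)^2/\ell_n^2}\,\big(1+O(N^{-1})\big).
$$
The Gaussian has total integral $\ell_n\sqrt{\pi/2}$, and all but a fraction $O(N^{-1})$ of it lies in $[c_n^-,c_n^+]$. Both claims follow. $\square$

## 4. Velocities and flows

Let $G$ be the Dirichlet Green function of $\Delta$ on $U$. Put
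$$
K=(K_1,K_2)=\nabla_z^\perp G(z,z'),\qquad\mathcal K[f](z)=\int_UK(z,z')f(z')J(z')\,dz'.
$$
Since $U$ is smooth, we have the standard bounds $|K|\le C|z-z'|^{-1}$ and $|\nabla_{z,z'}K|\le C|z-z'|^{-2}$.

Let $\mu(r)=r\log(e+1/r)$. This is an increasing Osgood modulus, and
$$
\mu(r)\le(r+r')\log(e+1/r')\qquad(r,r'>0). \tag{4}
$$

**Lemma 4.** Let $|f|\le1$.

(a) $\mathcal K[f]$ is tangent to $\partial U$, is bounded by $C$, and has modulus of continuity $C\mu$.

(b) Let $X,\hat X$ be homeomorphisms of $U$ that preserve $J\,dz$, with $|X-\hat X|\le d$ on $\operatorname{supp}f$. Then
$$\big|\mathcal K[f\circ X^{-1}]-\mathcal K[f\circ\hat X^{-1}]\big|\le C\mu(d).$$

(c) Suppose $f$ is supported in $B_{1/2}^+\cap\{y\le h\}$. Then $|\mathcal K[f]|\le C\mu(h)$ everywhere, and $|\mathcal K[f](z)|\le Ch^2/y$ when $y\ge2h$.

(d) For $z,z'\in B_{1/2}^+$,
$$
K_2(z,z')=\frac2\pi\,\frac{yy'(x-x')}{|z-z'|^2\,|z-\bar z'|^2}+O(yy').
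$$

*Proof.* Part (a) is classical [MP].

In (b), the difference at $z$ is $\int\big(K(z,Xp)-K(z,\hat Xp)\big)f(p)J(p)\,dp$. The set where $|z-Xp|\le2d$ contributes $O(d)$, by measure preservation. Elsewhere the integrand is $O(d\,|z-Xp|^{-2})$, because $U$ is convex. This part integrates to $O(\mu(d))$.

The first bound in (c) follows by integrating $|z-z'|^{-1}$ over the strip. For the second, $K(z,z')$ vanishes when $y'=0$, so $|K(z,z')|\le Cy'|z-z'|^{-2}$ for $y'\le y/2$. Integrate this over the strip.

In (d), the main term is the $x$-derivative of the half-plane Green function. The difference of the two Green functions is harmonic in each variable, and it is bounded on $B_{3/4}^+\times B_{3/4}^+$ by the maximum principle. It extends by odd reflection in $y$ and in $y'$, so its $x$-derivative is $O(yy')$. $\square$

Choose the constant $\bar\omega$ so that $\mathcal K[\bar\omega](0)=(1,0)$. By Hopf's lemma and comparison, $C^{-1}\le\bar\omega\le C$. Put $T=3c_{n_0}$ and
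$$
\mathcal C=\{\vartheta\in L^\infty((0,T)\times U):|\vartheta|\le\delta\}.
$$
In the weak-$*$ topology, $\mathcal C$ is compact, convex and metrizable. To each $\vartheta\in\mathcal C$ we associate $v=\mathcal K[\bar\omega+\vartheta]$. By Lemma 4(a) we can fix $\delta,r_0\in(0,1/2)$, independently of $n_0$, so that
$$
1/2\le v_1/J\le2\qquad\text{on }B_{r_0}^+. \tag{5}
$$

The field $v/J$ is locally log-Lipschitz in $U$. Along a trajectory, the distance $d$ to $\partial U$ satisfies $|\dot d|\le C\mu(d)$ by Lemma 4(a), so trajectories never reach the boundary. Hence $v/J$ generates a flow of homeomorphisms $X_t$ of $U$. They preserve $J\,dz$ because $\operatorname{div}v=0$. On compact subsets of $U$, the maps $X_t^{\pm1}$ are equicontinuous, uniformly in $t$ and $\vartheta$.

If $\vartheta_k\to\vartheta$ in $\mathcal C$, then the flows and their inverses converge locally uniformly. Indeed, $K(z(t),z')$ is integrable in $(t,z')$ for every continuous curve $z(t)$. Together with Lemma 4(a), this shows that any uniform limit of trajectories is a trajectory of the limit field, and such trajectories are unique.

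Let $\vartheta_0$ be continuous with $|\vartheta_0|\le\delta$. By the Schauder–Tychonoff theorem, the map $\vartheta\mapsto\vartheta_0\circ X_t^{-1}$ has a fixed point in $\mathcal C$. This gives a weak solution of (1) with datum $\bar\omega+\vartheta_0$ that is transported by its own flow. We call such solutions *Lagrangian*.

All trajectories used below pass within $O(T)$ of the origin, so they stay in $B_{r_0}^+$. They satisfy $|\dot y|\le C\mu(y)$, and therefore
$$
e^{-C|t-s|}\le\frac{\log y(t)}{\log y(s)}\le e^{C|t-s|}. \tag{6}
$$

## 5. A finite chain of packets

Fix $M>n_0$. All constants in Sections 5 and 6 are independent of $M$.

### Construction

Let $\vartheta\in\mathcal C$, with flow $X_t$. Set $t_M^\pm=0$, and let $Z_M$ be the trajectory with $Z_M(0)=c_M^++ih_M$. For $n=M-1,\dots,n_0$ in turn, let $Z_n$ be the trajectory with
$$
Z_n(t_{n+1}^+)=c_{n+1}^++ih_n,
$$
and let $t_n^\pm$ be the times at which $\operatorname{Re}Z_n=c_n^\pm$. Put $I_n=[t_{n+1}^+,t_n^-]$. By (5) these times exist, and
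$$
t_n^+<3c_n,\qquad t_n^+-t_n^-\le4w_n,\qquad c_n/4\le|I_n|\le2c_n. \tag{7}
$$
By (6), the height $\eta_n=\operatorname{Im}Z_n(t_n^+)$ equals $h_n(1+\tilde O(N^{-4}))$.

On $Q_n$ use the coordinates
$$
b=x-c_n^+,\qquad a=b+D_n(y)-D_n(\eta_n).
$$
By Lemma 3(c), the full rectangle $\{|a|\le2\lambda_n,\ |b|\le2L_n\}$ corresponds to a compact set $\Pi_n$ in the interior of $Q_n$. This set misses the patches, and on it
$$
y=h_n\big(1+O(N^{-1})\big),\qquad J\,dx\,dy=\sigma_n^{-1}\big(1+O(N^{-1})\big)\,da\,db. \tag{8}
$$

Define $\rho_n$ to be zero outside $\Pi_n$, and
$$
\rho_n=A_n\,\chi(a/\lambda_n)\,\chi(b/L_n)\cos(b/h_{n-1})\qquad\text{on }\Pi_n .
$$
To fix the amplitudes, let
$$\gamma=\frac1{2\pi}\int_0^{2\pi}\cos(\sin s)\,ds\in(0,1).$$
Put $\kappa_n=1-\gamma$ for $n<M$, and $\kappa_M=1$. Set $A_{n_0}=0$, and for $n>n_0$ define $A_n$ by
$$
\kappa_n\,\frac{3A_nh_n\lambda_n}{e\,\sigma_nh_{n-1}}\,|I_{n-1}|=\frac{h_{n-2}}{\sigma_{n-1}}. \tag{9}
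$$
Then $A_n=\tilde O(N^{-1})$. In particular $\sum_nA_n\le\delta$ for large $n_0$.

Put $E_n=X_{t_n^+}^{-1}(\Pi_n)$ and $\zeta_n=\rho_n\circ X_{t_n^+}$. We call $E_n$ *packet $n$*. For $p\in E_n$, let $a(p),b(p)$ be the coordinates of $X_{t_n^+}p$. The point $p_n=Z_n(0)$ lies in $E_n$ and has $a=b=0$.

By Section 4 and the transversality (5), the numbers $t_n^\pm$, $\eta_n$ and $A_n$ depend continuously on $\vartheta$. So
$$
\vartheta\longmapsto\sum_{n=n_0}^M\zeta_n\circ X_t^{-1}
$$
is a continuous map of $\mathcal C$ into itself. From now on, $\vartheta$ is a fixed point of this map. We compare two Lagrangian solutions:

* The solution $\bar\omega+\vartheta$, with datum $\omega_0^M=\bar\omega+\sum_{n\le M}\zeta_n$, field $v$ and flow $X_tp=x(t,p)+iy(t,p)$.
* A solution with datum $\omega_0^M-\zeta_M$, field $\hat v$ and flow $\hat X_tp=\hat x(t,p)+i\hat y(t,p)$.

The packets, their labels $a,b$ and the times $t_n^\pm$ are always those of the first solution.

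By (6) and (8), the following holds in both flows for $t\le\min(T,3c_{n-2})$:
$$
\text{packet }n\text{ lies at heights }h_n\big(1+\tilde O(N^{-1})\big),\quad\text{and all packets }m\ge n\text{ lie in }\{y\le2h_n\}. \tag{10}
$$

### Crossing a patch

**Lemma 5.** Let $n<M$. Let $v'$ be $v$ or $\hat v$, and assume $|v'-v|=\tilde O(h_n)$ on $[t_n^-,t_n^+]\times U$. Let $z=x+iy$ be the trajectory of a point of $E_n$ under $v'/J$. Assume $|z-Z_n|\le N^{14}h_n$ at one of the times $t_n^\pm$. Then for every $t\in[t_n^-,t_n^+]$,
$$
x(t_n^+)-c_n^++D_n(y(t))-D_n(\eta_n)=x(t_n^-)-c_n^-+\tilde O(h_n/N).
$$

*Proof.* Put $E(t)=\xi_n(z(t))-\xi_n(Z_n(t))$. At the given time $|E|\le CN^{14}h_n$. While $z\in Q_n$, Lemma 3(c) gives
$$|z-Z_n|\le C(|E|+N^{14}h_n).$$
Since $\partial_x\xi_n=J$ and $\dot y=\tilde O(h_n)$,
$$
\frac d{dt}\xi_n(z)=v_1'(z)+\partial_y\xi_n\,\dot y=v_1'(z)+\tilde O(N^{14}h_n).
$$
The same holds for $Z_n$, with $v$ in place of $v'$. By Lemma 4(a) and (4), it follows that $\dot E=\tilde O(|E|+N^{14}h_n)$.

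The time interval has length at most $4N^{-15}$. By Gronwall's inequality, $E$ varies by $\tilde O(h_n/N)$. In particular $|z-Z_n|\le CN^{14}h_n\ll w_n$. Together with (10), this keeps $z$ in $Q_n$ throughout.

Near $Z_n(t_n^\pm)$, Lemma 3(b) gives $J=1+O(N^{-16})$. So, up to errors $O(h_n/N)$,
$$
E(t_n^-)=x(t_n^-)-c_n^-,\qquad E(t_n^+)=x(t_n^+)-c_n^++D_n(y(t_n^+))-D_n(\eta_n).
$$
Finally, $D_n(y(t))$ varies by $\tilde O(N^{14}h_nw_n)=\tilde O(h_n/N)$ on the interval. $\square$

For the first flow, the distance hypothesis holds at $t_n^+$ by the definition of $\Pi_n$. Thus, for $n<M$,
$$
x(t_n^-,p)=c_n^-+a(p)+\tilde O(h_n/N)\qquad(p\in E_n). \tag{11}
$$

### Stability before the crossing

**Lemma 6.** For $n<M$,
$$
d_n:=\sup\big\{|X_tp-\hat X_tp|:\ p\in E_{n_0}\cup\dots\cup E_n,\ t\le t_n^-\big\}=\tilde O(N^{-9}h_n).
$$
Moreover, for $m\le n$ and $t\le t_n^-$, both $X_tE_m$ and $\hat X_tE_m$ lie in
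$$S_m=U\cap\{x\le c_m-w_m/2,\ y\ge h_m/2\}.$$
This set is convex and meets no patch.

*Proof.* The set $S_m$ lies to the left of the patches $P_j$ with $j\le m$, and above those with $j>m$.

Let $d(t)$ be the supremum over $p$ at time $t$, so that $d(0)=0$. By (5) and (11), $X_tE_m\subset\{x\le c_m-3w_m/4\}$ for $t\le t_m^-$. As long as $d(t)\le h_n$, this and (10) place both images of $E_m$ in $S_m$. On $S_m$, the function $1/J$ has Lipschitz constant $C$.

Now compare $v(X_tp)$ with $\hat v(\hat X_tp)$. The constant $\bar\omega$ and the packets $m\le n$ contribute at most $C\mu(d)$ to the difference, by Lemma 4(a,b). By Lemma 4(c) and (10), the packets $m>n$ contribute
$$\tilde O(N^{-1}h_{n+1}^2/h_n)=\tilde O(N^{-5}h_n)$$
to each field. Since $t_n^-\le3N^{-4}$,
$$
d(t)\le\tilde O(N^{-9}h_n)+C\int_0^t\mu(d(s))\,ds .
$$
Apply (4) with $r'=N^{-9}h_n$, and then Gronwall's inequality. This gives $d(t)=\tilde O(N^{-9}h_n)\ll h_n$, so the condition $d\le h_n$ persists up to $t_n^-$. $\square$

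Let $n_0<n<M$. On $[t_n^-,t_n^+]$, apply Lemma 4(b) to the packets $m<n$ and Lemma 4(c) to the others. This gives
$$|v-\hat v|\le C\mu(d_{n-1})+C\mu(2h_n)=\tilde O(h_n).$$
By (10), (11) and Lemma 6, the distance hypothesis of Lemma 5 holds at $t_n^-$ for the second flow. Subtract the conclusions of Lemma 5 for the two flows, with $t=t_n^-$, and use Lemma 3(c). For $p\in E_n$ we obtain
$$
(\hat x-x)(t_n^+,p)=-\sigma_n\big(1+\tilde O(N^{-1})\big)\,(y-\hat y)(t_n^-,p)+\tilde O(h_n/N). \tag{12}
$$

### Motion between patches

**Lemma 7.** Let $n<M$ and $p,q\in E_n\cup E_{n+1}$, and put $Y(t)=X_tp-X_tq$. For $s,t\in I_n$,
$$
Y(t)=Y(s)+\tilde O\big(N^{-4}(|Y(s)|+h_n)\big).
$$
The same holds for $\hat X$, with packet $M$ omitted.

*Proof.* The set $U\cap\{c_{n+1}+w_{n+1}/2\le x\le c_n-w_n/2\}$ is convex and meets no patch. While both trajectories lie in it,
$$|\dot Y|\le C\mu(|Y|)=\tilde O(|Y|+h_n),$$
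and Gronwall's inequality gives the estimate. It remains to check that they stay in this set.

During $I_n$, in either flow, the abscissa of the trajectory of $p_n$ is within $h_n$ of $[c_{n+1}^+,c_n^-]$. Every other trajectory in question is within $N^{14}h_n$ of that one at an endpoint of $I_n$:

* For $E_n$ this holds at $t_n^-$, by (10), (11) and Lemma 6.
* For $E_{n+1}$ it holds at $t_{n+1}^+$, by the definition of $\Pi_{n+1}$. For the second flow we also use (10), (12) and Lemma 6.

Since $N^{14}h_n\ll w_{n+1}$, the estimate with $q=p_n$ and a continuity argument keep all these trajectories in the set. $\square$

For $n<M$, define the *phase* of $p\in E_n$ by
$$
\phi_n(p)=\big(x(t_{n+1}^+,p)-c_{n+1}^+\big)/h_n .
$$
Then $\phi_n(p_n)=0$. By (10), (11) and Lemma 7, for $p,q\in E_n$,
$$
|\phi_n(p)|\le3\lambda_n/h_n, \tag{13}
$$
$$
\phi_n(p)-\phi_n(q)=\frac{a(p)-a(q)}{h_n}+\tilde O(N^{-1})\qquad\text{if }|a(p)-a(q)|\le2\pi h_n. \tag{14}
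$$

## 6. Passing the difference from one packet to the next

For $n<M$ and $p\in E_n$, define $r_n(p)$ by
$$
(y-\hat y)(t_n^-,p)=\frac{h_{n-1}}{\sigma_n}\big(\sin\phi_n(p)+r_n(p)\big). \tag{15}
$$
Put $\epsilon_n=\sup_{E_n}|r_n|$ for $n<M$, and $\epsilon_M=0$.

**Proposition 8.** If $n_0<n\le M$ and $\epsilon_n\le1$, then $\epsilon_{n-1}\le C\epsilon_n+\tilde O(N^{-1})$.

*Proof.* Write $h=h_n$ and $H=h_{n-1}=N^2h$. Fix $q\in E_{n-1}$ and put $\varphi=\phi_{n-1}(q)$. The contribution of packet $n$ to $v_2(t,X_tq)$ is
$$
W(t)=\int_{E_n}K_2(X_tq,X_tp)\,\zeta_n(p)J(p)\,dp .
$$
If $n<M$, define $\hat W$ in the same way using $\hat X$. If $n=M$, put $\hat W=0$.

**Step 1: only packet $n$ matters, and only during $I_{n-1}$.** We claim that
$$
(y-\hat y)(t_{n-1}^-,q)=\int_{I_{n-1}}(W-\hat W)\,dt+\tilde O(N^{-13}H). \tag{16}
$$

Let $t\le t_{n-1}^-$, so that $t=\tilde O(N^{-4})$. Both positions of $q$ lie in $S_{n-1}$, within $\tilde O(N^{-4})$ of the origin. By Lemma 3(b), the two values of $1/J$ are $1+\tilde O(N^{-16})$, and they differ by $O(d_{n-1})=\tilde O(N^{-9}H)$. The contributions to $v_2(X_tq)-\hat v_2(\hat X_tq)$ are as follows.

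* The constant $\bar\omega$ and the packets $m<n$ give $O(\mu(d_{n-1}))=\tilde O(N^{-9}H)$, by Lemma 4(a,b).
* The packets $m>n$ give $\tilde O(N^{-1}h_{n+1}^2/H)=\tilde O(N^{-9}H)$, by Lemma 4(c).
* Packet $n$ gives $W-\hat W$. By Lemma 4(c), both $W$ and $\hat W$ are $\tilde O(N^{-5}H)$.

Therefore
$$\frac d{dt}(y-\hat y)(t,q)=W-\hat W+\tilde O(N^{-9}H).$$
If $n=M$, then $I_{n-1}$ starts at time $0$ and (16) follows. If $n<M$, Lemma 4(a,b) gives $W-\hat W=O(\mu(d_n))=\tilde O(N^{-9}H)$ on $[0,t_n^-]$. The interval $[t_n^-,t_n^+]$ contributes $\tilde O(N^{-20}H)$ to the integral. This proves (16).

**Step 2: the kernel.** For $p\in E_n$ put $s=b(p)/H$. At time $t_n^+$ we have, by definition,
$$
x(t_n^+,q)-x(t_n^+,p)=H(\varphi-s).
$$
If $n<M$, then (12), (15) and Lemma 6 give
$$
\hat x(t_n^+,q)-\hat x(t_n^+,p)=H\big(\varphi-s+\sin\phi_n(p)+r_n(p)+\tilde O(N^{-1})\big).
$$
Write $\langle s\rangle=1+|s|$. By Lemma 7 with index $n-1$, these differences change by $\tilde O(N^{-4}H\langle\varphi-s\rangle)$ during $I_{n-1}$. By (10), the heights of $q$ and $p$ are $H$ and $h$, up to factors $1+\tilde O(N^{-1})$.

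Let
$$k(s)=\frac{2s}{\pi(1+s^2)^2}.$$
For $t\in I_{n-1}$, Lemma 4(d) now yields
$$
K_2(X_tq,X_tp)=\frac h{H^2}\Big[k(\varphi-s)+\tilde O(N^{-1})\langle\varphi-s\rangle^{-3}\Big], \tag{17}
$$
and, if $n<M$,
$$
K_2(\hat X_tq,\hat X_tp)=\frac h{H^2}\Big[k\big(\varphi-s+\sin\phi_n(p)\big)+\big(O(\epsilon_n)+\tilde O(N^{-1})\big)\langle\varphi-s\rangle^{-3}\Big]. \tag{18}
$$
The remainder $O(hH)$ from Lemma 4(d) has been absorbed, because $\langle\varphi-s\rangle\le N^{12}$ and $H^3\le N^{-37}$.

**Step 3: integration.** By measure preservation and (8),
$$
\zeta_n(p)J(p)\,dp=\frac{A_nH}{\sigma_n}\big(1+O(N^{-1})\big)\,\chi(a/\lambda_n)\,\chi(Hs/L_n)\cos s\;da\,ds .
$$
The function $-k$ is the derivative of the Poisson kernel $1/(\pi(1+s^2))$, so $k*\cos=e^{-1}\sin$. By (13), $|\varphi|\le\frac3{10}L_n/H$, and we know that $L_n/H\ge N$. Hence, uniformly for $|\tau|\le1$,
$$
\int k(\varphi+\tau-s)\,\chi(Hs/L_n)\cos s\,ds=e^{-1}\sin(\varphi+\tau)+O(N^{-1}). \tag{19}
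$$
Put $\Gamma=3A_nh\lambda_n/(e\sigma_nH)$. From (17) and (19),
$$
W(t)=\Gamma\big(\sin\varphi+\tilde O(N^{-1})\big)\qquad(t\in I_{n-1}).
$$

Now let $n<M$. Partition the $a$-axis into intervals $\Lambda$ of length $2\pi h$. By (14), for each $\Lambda$ there is a constant $\theta_\Lambda$, independent of $b$, such that
$$\phi_n(p)=a(p)/h+\theta_\Lambda+\tilde O(N^{-1})\qquad\text{whenever }a(p)\in\Lambda .$$
Insert this in (18), and integrate in $s$ using (19). For the remaining integral in $a$, note that for every value of $\theta_\Lambda$,
$$
\frac1{|\Lambda|}\int_\Lambda\sin\big(\varphi+\sin(a/h+\theta_\Lambda)\big)\,da=\gamma\sin\varphi .
$$
Also, $\chi(a/\lambda_n)$ varies by $O(N^{-11})$ on each $\Lambda$. Summing over the intervals that meet $[-2\lambda_n,2\lambda_n]$ gives
$$
\hat W(t)=\Gamma\big(\gamma\sin\varphi+O(\epsilon_n)+\tilde O(N^{-1})\big).
$$

So in all cases, including $n=M$,
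$$W-\hat W=\kappa_n\Gamma\big(\sin\varphi+O(\epsilon_n)+\tilde O(N^{-1})\big)\qquad\text{on }I_{n-1}.$$
By (9), $\kappa_n\Gamma|I_{n-1}|=h_{n-2}/\sigma_{n-1}$, and this number is at least $N^{-12}H$. Thus (16) becomes
$$
(y-\hat y)(t_{n-1}^-,q)=\frac{h_{n-2}}{\sigma_{n-1}}\big(\sin\varphi+O(\epsilon_n)+\tilde O(N^{-1})\big).
$$
Comparing with (15) proves the proposition. $\square$

## 7. Proof of Theorem 1

**A separation independent of $M$.** Fix $n_0$ so large that all the preceding estimates hold, that $\sum_nA_n\le\varepsilon\bar\omega$, and that
$$\sum_{m>n_0}\frac{C^mm^C}{m!}\le\frac14 .$$
Here $C\ge1$ bounds the constants in Proposition 8. Downward induction from $\epsilon_M=0$ gives
$$\epsilon_n\le\sum_{m=n+1}^M\frac{C^{m-n-1}m^C}{m!}\le\frac14\qquad(n_0\le n<M).$$

Take $p\in E_{n_0}$ with $a(p)=\pi h_{n_0}/2$. By (14) with $q=p_{n_0}$, we have $\sin\phi_{n_0}(p)\ge3/4$. So (15) gives
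$$
\big|X_{t_{n_0}^-}p-\hat X_{t_{n_0}^-}p\big|\ge\frac{h_{n_0-1}}{2\sigma_{n_0}} .
$$
Up to that time, both trajectories lie in $S_{n_0}$. Their distance $d$ therefore satisfies
$$d(t)\le CT\|v-\hat v\|_\infty+C\int_0^t\mu(d),$$
where the norm is taken over $[0,T]\times U$. By Osgood's lemma there is $c_*>0$, depending on $n_0$ but not on $M$, such that
$$
\|v-\hat v\|_\infty\ge c_* . \tag{20}
$$

**Intermediate solutions.** For $s\in[0,1]$, let $v^{M,s}$ be the field of a Lagrangian solution with datum $\omega_0^M-s\zeta_M$. We take $v^{M,0}=v$ and $v^{M,1}=\hat v$.

For fixed $M$, all packets remain in one compact convex subset of $U$ under all these flows, and $1/J$ is Lipschitz on that set. Let $d(t)$ be the largest distance between the flows for $s$ and $s'$ on the packets. By Lemma 4(a,b),
$$
\|(v^{M,s}-v^{M,s'})(t)\|_{L^\infty(U)}\le C\big(|s-s'|+\mu(d(t))\big),\qquad d(t)\le C_M\int_0^t\big(|s-s'|+\mu(d)\big).
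$$
By Osgood's lemma, $s\mapsto v^{M,s}$ is continuous in the uniform norm. In view of (20), for each $r\in[0,c_*]$ there is $s_M(r)\in[0,1]$ with
$$
\|v^{M,s_M(r)}-v^{M,0}\|_\infty=r. \tag{21}
$$

**The limit $M\to\infty$.** The domain does not depend on $M$. The functions $\zeta_n$ do, but for each fixed $n$ they are equicontinuous in $M$. Indeed, the $\rho_n$ are uniformly Lipschitz and supported in $Q_n$, and the flows are equicontinuous on compact sets. Moreover $\|\zeta_n\|_\infty\le n^C/n!$. So along a subsequence, $\omega_0^M$ converges uniformly to some $\omega_0\in C(\overline U)$ with $|\omega_0-\bar\omega|\le\varepsilon\bar\omega$. The data $\omega_0^M-s\zeta_M$ have the same limit, uniformly in $s$.

All the vorticities are uniformly bounded. The fields $v^{M,s}$ share the spatial modulus $C\mu$, and by (1) they are uniformly Lipschitz in time with values in $L^2$. They are therefore precompact in $C([0,T]\times\overline U)$. Pass to a further subsequence along which $v^{M,0}\to v^*$ uniformly.

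Now fix $r\in[0,c_*]$. Along a subsequence of the last one, $v^{M,s_M(r)}$ converges uniformly to a field $v^{(r)}$, and the corresponding vorticities converge weak-$*$. These convergences allow us to pass to the limit in the weak form of (1). We obtain a Yudovich solution with datum $\omega_0$ and field $v^{(r)}$. By (21),
$$\|v^{(r)}-v^*\|_\infty=r .$$
So different values of $r$ give different solutions.

Transfer these solutions to $\Omega=\Phi(U)$, which has the required regularity by Lemma 3(a). Each solution is weak-$*$ continuous in time, so it can be continued past $T$ by the existence theorem of [GL]. Finally, the rescaling $\omega\mapsto\bar\omega^{-1}\omega(t/\bar\omega,\cdot)$ preserves the equations and brings the datum within $\varepsilon$ of $1$. $\square$
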